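\documentclass[11pt]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,array}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F_q}
\newcommand{\A}{\mathcal A}

\title[Extension theorems beyond the $L^2$ range]{Extension theorems beyond the $L^2$ range for paraboloids in the finite field setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the extension problem for the paraboloid in $\F^d$, where $q$ is any odd prime power and $d\ge5$. We prove the $L^p\to L^r$ estimate whenever $r\ge\frac{d+1}{d-1}p'$ and $r\ge 2+\frac{4}{d-1+c_0\log d}$, where $c_0>0$ is an absolute constant. In all large dimensions this passes every exponent $r$ that an $L^2\to L^r$ estimate can have, including the sharp exponent $(2d+4)/d$ for even $d$ and the conjectured exponent $(2d+6)/(d+1)$ for $d=4\ell+3$. When the paraboloid contains a subspace of dimension $(d-1)/2$, the range of $p$ is sharp, and the extension conjecture follows for these $r$.
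\end{abstract}

\maketitle

\section{Introduction}

Stein's extension problem asks for which $p$ and $r$ the operator $f\mapsto(fd\sigma)^\vee$, associated with a hypersurface in $\mathbb R^d$, maps $L^p$ to $L^r$. Mockenhaupt and Tao \cite{MT04} transferred the question to finite fields. We first recall their formulation.

Let $\F$ be a finite field of odd order $q$, and let $\chi$ be a nontrivial additive character. We give $\F^d$ the counting measure $dm$, and we give the paraboloid
$$P=\{\xi\in\F^d:\ \xi_d=\xi_1^2+\cdots+\xi_{d-1}^2\}$$
the normalized counting measure $d\sigma$. For $f:P\to\mathbb C$, put
$$(fd\sigma)^\vee(m)=\frac1{|P|}\sum_{\xi\in P}f(\xi)\chi(m\cdot\xi).$$
Let $R_P^*(p\to r)$ be the best constant in the inequality
$$\|(fd\sigma)^\vee\|_{L^r(\F^d,dm)}\le R^*_P(p\to r)\,\|f\|_{L^p(P,d\sigma)}.$$
We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $d,p,r$ but not on $q$. The H\"older conjugate of $p$ is $p'$, and a set is identified with its indicator function. The problem is to decide when $R^*_P(p\to r)\lesssim1$.

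One must have $r\ge 2d/(d-1)$, and this is expected to be the true threshold for $r$. The admissible $p$ depend on the subspaces lying on $P$. Following Koh \cite{Ko20}, we separate three cases:
\begin{itemize}
\item[(A)] $d$ is even;
\item[(B)] $d\equiv3\pmod 4$ and $-1$ is not a square in $\F$;
\item[(C)] $d\equiv1\pmod4$, or $d$ is odd and $-1$ is a square in $\F$.
\end{itemize}
In case (C) the expected answer is the following (see \cite{MT04} and \cite[Section 2]{Ko20}).

\begin{conjecture}\label{conj}
In case {\rm(C)}, $R_P^*(p\to r)\lesssim1$ if and only if $r\ge\frac{2d}{d-1}$ and $r\ge\frac{d+1}{d-1}\,p'$.
\end{conjecture}

In all three cases, Mockenhaupt and Tao proved the Stein--Tomas estimate
\begin{equation}\label{ST}
R_P^*\Big(2\to\frac{2d+2}{d-1}\Big)\lesssim1 .
\end{equation}
Most later work has kept $p=2$. In cases (A) and (B), the exponent $r$ was lowered by Iosevich and Koh \cite{IK10}, by A.~Lewko and M.~Lewko \cite{LL12}, and by Koh \cite{Ko20}. The exponent $(2d+4)/d$ was then reached for even $d\ge8$ by Iosevich, Koh and Lewko \cite{IKL20}, for $d=6$ by Lewko \cite{Le26a}, and for $d=4$ and prime $q$ by Rudnev and Shkredov \cite{RS18}. Koh, Pham and Vinh \cite{KPV21} obtained the same exponent in case (B) for $d\ge7$. For $d=3$ and primes $q\equiv3\pmod4$, the range $r>10/3$ follows from a recent Szemer\'edi--Trotter theorem \cite{Le26b}; see also \cite{MX26}.

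There is little room left with $p=2$. An $L^2\to L^r$ estimate forces $r$ to be at least
\begin{equation}\label{barrier}
2+\frac4d\ \text{ in case (A)},\qquad 2+\frac4{d+1}\ \text{ in case (B)},\qquad 2+\frac4{d-1}\ \text{ in case (C)}.
\end{equation}
As far as we know, the literature contains no estimate below these exponents in cases (A) and (B), even for $p=\infty$. In case (C), the closest earlier work is due to Lewko \cite{Le19}. Using Kakeya maximal estimates, he showed that if $-1$ is a square, then
\begin{equation}\label{Lewko}
R^*_P\Big(\frac{2d+2}{d-1}\to\frac{2d+2}{d-1}-\delta_d\Big)\lesssim1
\end{equation}
for some recursively defined $\delta_d>0$. He obtained estimates with the sharp $p$ for $d=3$, but not in higher dimensions.

\subsection{Statement of main results}
Our main theorem makes no assumption on the parity of $d$ or on the field.

\begin{theorem}\label{main1}
There is an absolute constant $c_0>0$ with the following property. Let $d\ge5$, and put
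$$r_d=2+\frac{4}{d-1+c_0\log d}.$$
If $r\ge r_d$ and $r\ge\frac{d+1}{d-1}\,p'$, then $R_P^*(p\to r)\lesssim1$.
\end{theorem}

The smallest $p$ allowed for $r=r_d$ is $p_d=2+O(d^{-2}\log d)$. In case (C) the condition on $p$ is necessary, so we obtain a sharp result below the Stein--Tomas exponent in every odd dimension $d\ge5$.

\begin{theorem}\label{main2}
In case {\rm(C)} with $d\ge5$, Conjecture \ref{conj} is true for every $r\ge r_d$. That is, for such $r$,
$$R_P^*(p\to r)\lesssim1\iff r\ge\frac{d+1}{d-1}\,p'.$$
\end{theorem}

In the other two cases, the point is that $r_d$ passes the exponents in \eqref{barrier}, by an amount that is unbounded on the scale $d^{-2}$.

\begin{corollary}\label{cor}
For every $M>0$ there is $d(M)$ such that, for all $d\ge d(M)$ and all odd $q$,
$$R_P^*(r\to r)\lesssim1\qquad\text{for}\quad r\ge2+\frac4{d+M}.$$
\end{corollary}

These results do not reach the conjectured threshold $2+\frac2{d-1}$, and the leading term $4/d$ is unchanged. The constant $c_0$ is effective but small, so in cases (A) and (B) we improve the known range only for large $d$.

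Let us describe the proof. Carbery's slicing method, as used in \cite{MT04,Ko20,IKL20}, estimates the contribution of each horizontal slice separately. We use four slices together. Suppose that $(fd\sigma)^\vee$ concentrates on about $q^{(d-1)/2}$ points at each of two heights $t_1,t_2$. Then a cutoff at a third height $s$ acts like a quadratic phase times a function with small Fourier algebra norm. If
$$\frac1{t_2-s}=\frac1{t_1-s}+\frac1{t_3-s},$$
the same phase turns concentration at height $t_3$ into concentration of $f$ on $P$. This is impossible when $f$ is spread out. An incidence estimate supplies many such quadruples of heights. The argument needs cutoffs that are bounded and also close to functions of small algebra norm, and we build them by clustering in the Ruzsa distance.

Several ingredients have well-known ancestors. Additive combinatorics on slices was introduced into the Kakeya problem by Bourgain \cite{Bo99}, and the relation above is the four-slice configuration of Katz and Tao \cite{KT99}. Additive energy was applied to systems of quadratic phases in \cite{BDFKK11}. Lemma \ref{mix} follows the eigenvalue method of Vinh \cite{Vi11}, and Lemma \ref{cluster} uses the ball-growing argument of Awerbuch \cite{Aw85}.

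Section 2 recalls the necessary conditions and rewrites the problem in terms of slices. Section 3 contains the preliminary lemmas. The main theorems are proved in Section 4, which ends with a table of results.

\section{Necessary conditions and a reformulation by slices}

If $P$ contains an affine subspace of dimension $k$, then by \cite{MT04} the bound $R^*_P(p\to r)\lesssim1$ requires
\begin{equation}\label{nec}
r\ge\frac{2d}{d-1}\qquad\text{and}\qquad r\ge\frac{d-k}{d-1-k}\,p'.
\end{equation}
In cases (A), (B), (C) one can take $k=\frac{d-2}2,\ \frac{d-3}2,\ \frac{d-1}2$, respectively \cite[Section 2]{Ko20}. This gives \eqref{barrier} and the necessity in Theorem \ref{main2}.

From now on, $n=d-1$ and $Q(x)=x\cdot x$ for $x\in\F^n$. We identify $P$ with $\F^n$ through $\xi\mapsto(\xi,Q(\xi))$. The norms $\|\cdot\|_p$ and the inner product on $\F^n$ are taken with counting measure, and $\|\cdot\|$ is the operator norm on $\ell^2(\F^n)$. For $v:\F^n\to\mathbb C$, put
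$$\widehat v(k)=\sum_{x\in\F^n}v(x)\chi(-k\cdot x),\qquad \|v\|_{\A}=q^{-n}\|\widehat v\|_1 .$$
Fourier inversion gives $\|v\|_\infty\le\|v\|_\A$. The additive energy of $G\subset\F^n$ is
$$\Lambda(G)=|\{(x,y,z,w)\in G^4:x+y=z+w\}|=q^{-n}\|\widehat G\|_4^4.$$

For $t\in\F$, define the unitary operator
$$U_tf(x)=q^{-n/2}\sum_{\xi\in\F^n}f(\xi)\chi\big(x\cdot\xi+tQ(\xi)\big),$$
so that
\begin{equation}\label{slice}
(fd\sigma)^\vee(x,t)=q^{-n/2}U_tf(x).
\end{equation}
We regard $P$ itself as one more slice, and let $U_\infty$ be the identity. Put
$$\|h\|_{[t]}=\|U_th\|_1\quad(t\in\F\cup\{\infty\}),\qquad M_s(v)h=U_s^*(v\cdot U_sh)\quad(s\in\F).$$
Thus $\|h\|_{[t]}$ measures how widely $h$ is spread at height $t$, and $M_s(v)$ is multiplication by $v$ at height $s$. Note that $\|M_s(v)\|=\|v\|_\infty$.

Theorem \ref{main1} will be deduced from the next proposition. It says that a function which is spread out on $P$ cannot concentrate on small sets at many heights.

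\begin{proposition}\label{key}
There is an absolute constant $C_0\ge32$ with the following property. Let $K\ge2$ and $\kappa=\log_qK$. For $t\in\F$, let $G_t\subset\F^n$ satisfy $|G_t|\le Kq^{n/2}$. If
\begin{equation}\label{flat}
\|f\|_2\le1\qquad\text{and}\qquad\|f\|_\infty^2\le K^{-C_0^{1+\kappa}}q^{-n/2},
\end{equation}
then
$$\frac1q\sum_{t\in\F}\sum_{x\in G_t}|U_tf(x)|^2\le C_0(1+\kappa)^2\big(K^{-1}+q^{-1/16}\big).$$
\end{proposition}

\section{Preliminary lemmas}

For $s\in\F$, put
$$\tau_s(t)=\frac1{4(t-s)}\quad(t\in\F,\ t\ne s),\qquad\tau_s(\infty)=0.$$

\begin{lemma}\label{kernel}
Let $s\in\F$, let $t,u\in\F\cup\{\infty\}$ be different from $s$, and put $\gamma=\tau_s(u)-\tau_s(t)$. Given $v:\F^n\to\mathbb C$, let $F=v\cdot\chi(\gamma Q)$. Then, for all $h$ and $h'$,
\begin{align}
\|M_s(v)h\|_{[t]}&\le\|F\|_\A\,\|h\|_{[u]},\label{k1}\\
|\langle M_s(v)h,h'\rangle|&\le q^{-n}\|\widehat F\|_\infty\,\|h\|_{[u]}\,\|h'\|_{[t]},\label{k2}\\
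\|M_s(v)h\|_2&\le q^{-n/2}\|v\|_2\,\|h\|_{[u]},\label{k3}\\
\|M_s(v)h\|_{[s]}&\le\|v\|_2\,\|h\|_2.\label{k4}
\end{align}
\end{lemma}

\begin{proof}
For $t\in\F$, completing the square and evaluating the Gauss sum shows that the kernel of $U_sU_t^*$ is
$$q^{-n}\sum_\xi\chi\big((x-y)\cdot\xi+(s-t)Q(\xi)\big)=\epsilon\,q^{-n/2}\chi\big(\tau_s(t)Q(x-y)\big),$$
where $|\epsilon|=1$ and $\epsilon$ depends only on $s,t$. For $t=\infty$, the kernel is $q^{-n/2}\chi(x\cdot y+sQ(y))$. In both cases it has the form
\begin{equation}\label{ker1}
q^{-n/2}\chi\big(\tau_s(t)Q(x)+\beta_t\,x\cdot y\big)\,\epsilon_t(y),\qquad\beta_t\in\F^*,\quad|\epsilon_t(y)|=1 .
\end{equation}
Therefore the kernel of $U_tM_s(v)U_u^*=(U_sU_t^*)^*\,v\,(U_sU_u^*)$ at $(y,z)$ has absolute value
\begin{equation}\label{ker2}
q^{-n}\big|\widehat F(\beta_ty-\beta_uz)\big|.
\end{equation}
Summing \eqref{ker2} in $y$ gives \eqref{k1}, and taking its maximum gives \eqref{k2}. By \eqref{ker1}, $\|U_sh\|_\infty\le q^{-n/2}\|h\|_{[u]}$, which gives \eqref{k3}. Finally, \eqref{k4} is the Cauchy--Schwarz inequality.
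\end{proof}

The first bound in the next lemma is the Stein--Tomas argument. The second disposes of slices with small additive energy.

\begin{lemma}\label{two}
Suppose that $|G_t|\le N$ and $\Lambda(G_t)\le\Lambda_0$ for all $t\in\F$. If $\|f\|_2\le1$, then
$$\frac1q\sum_{t\in\F}\sum_{x\in G_t}|U_tf(x)|^2\le\frac1q+\min\Big\{q^{-n/2}N,\ \big(q^{-3n/2}\Lambda_0\big)^{1/4}\Big\}.$$
\end{lemma}

\begin{proof}
Let $\Pi_t=M_t(G_t)$, which is an orthogonal projection. The left side is at most $q^{-1}\|\sum_t\Pi_t\|$. The operator $\sum_t\Pi_t$ has the same norm as the block matrix $(\Pi_s\Pi_t)_{s,t}$, so
$$\Big\|\sum_t\Pi_t\Big\|\le1+q\max_{s\ne t}\|\Pi_s\Pi_t\|.$$
Let $s\ne t$. By \eqref{ker1}, the Hilbert--Schmidt norm of $\Pi_s\Pi_t$ is at most $q^{-n/2}N$. Next, we use \eqref{ker2} with $u=t$ to compute the Hilbert--Schmidt norm of $\Pi_t\Pi_s\Pi_t$. With the Cauchy--Schwarz inequality, this gives
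$$\|\Pi_s\Pi_t\|^4=\|\Pi_t\Pi_s\Pi_t\|^2\le q^{-2n}\sum_{y,z\in G_t}\big|\widehat{G_s}(\beta_t(y-z))\big|^2\le q^{-2n}\Lambda(G_t)^{1/2}\big(q^n\Lambda(G_s)\big)^{1/2}.$$
The right side is at most $q^{-3n/2}\Lambda_0$.
\end{proof}

We shall average over the following set of quadruples of heights:
$$I=\big\{(t_1,s,t_2,t_3)\in\F^4:\ t_2\ne t_3,\ \ (t_1-t_2)(t_3-t_2)=(s-t_2)^2\big\}.$$
Clearly $|I|\le q^3$. If $s\notin\{t_1,t_2,t_3\}$, then the equation defining $I$ is equivalent to
\begin{equation}\label{schur}
\tau_s(t_2)-\tau_s(t_1)=\tau_s(t_3).
\end{equation}
If a quadruple in $I$ has $s\in\{t_1,t_2,t_3\}$, then $s=t_1=t_2$ or $s=t_1=t_3$. There are at most $2q^2$ such quadruples.

\begin{lemma}\label{mix}
Let $\Phi$ and $\Psi$ be maps from $\F^2$ to the unit ball of a Hilbert space. Then
$$\bigg|\sum_{(t_1,s,t_2,t_3)\in I}\langle\Phi(t_2,t_3),\Psi(t_1,s)\rangle-\frac1q\sum_{(t_1,s,t_2,t_3)\in\F^4}\langle\Phi(t_2,t_3),\Psi(t_1,s)\rangle\bigg|\le3q^{5/2}.$$
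\end{lemma}

\begin{proof}
Let $\Gamma$ be the $0$--$1$ matrix of $I$, with rows indexed by the pairs $(b,c)=(t_2,t_3)$, $b\ne c$, and columns indexed by the points $(t_1,s)$. Put $u=c-b$. The row $(b,c)$ is the parabola $t_1=b+(s-b)^2/u$, which has $q$ points. The common points of the rows $(b,c)$ and $(b',c')$ correspond to the solutions $s$ of
$$u'(s-b)^2-u(s-b')^2+uu'(b-b')=0.$$
If $u\ne u'$, this is a quadratic equation with discriminant $4uu'(b-b')(c-c')$. If $u=u'$ and $b\ne b'$, it has exactly one solution.

Let $\eta$ be the quadratic character, with $\eta(0)=0$. We have shown that
$$\Gamma\Gamma^T=\mathbf J+\mathbf S-\mathbf Z+q\mathbf I .$$
Here $\mathbf J$ is the all-ones matrix, $\mathbf S$ has entries $\eta(u)\eta(u')\eta(b-b')\eta(c-c')$, and $\mathbf Z$ has entry $1$ when $u=u'$ and $0$ otherwise. The matrix $\mathbf Z$ is positive semidefinite. The eigenvalues of the circulant matrix $(\eta(b-b'))_{b,b'}$ are Gauss sums or zero, so it has norm $q^{1/2}$. Up to conjugation by signs, $\mathbf S$ is a submatrix of its tensor square. Hence $\|\mathbf S\|\le q$.

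Let $\Gamma_0$ be obtained by subtracting $1/q$ from each entry of $\Gamma$. Then $\Gamma_0\Gamma_0^T=\Gamma\Gamma^T-\mathbf J\le2q\mathbf I$, so $\|\Gamma_0\|\le(2q)^{1/2}$. The same bound holds for Hilbert space valued vectors. The terms with $t_2\ne t_3$ therefore contribute at most $(2q)^{1/2}q^2$. Those with $t_2=t_3$ contribute at most $q^2$.
\end{proof}

We need three standard facts about nonempty finite subsets of an abelian group; see \cite[Sections 2.3, 2.5 and 6.5]{TV06}.

\begin{lemma}\label{add}
The following statements hold.
\begin{enumerate}
\item {\rm(Ruzsa)} $|X-Z|\,|Y|\le|X-Y|\,|Y-Z|$.
\item {\rm(Pl\"unnecke--Ruzsa)} If $|H-H|\le D|H|$, then $|H+H-H-H|\le D^4|H|$.
\item {\rm(Balog--Szemer\'edi--Gowers)} There is an absolute constant $C\ge1$ such that, if $D\ge2$ and $\Lambda(E)\ge|E|^3/D$, then some $H\subset E$ satisfies $|H|\ge D^{-C}|E|$ and $|H-H|\le D^C|H|$.
\end{enumerate}
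\end{lemma}

We now define the cutoffs for which the four-slice argument works.

\begin{definition}
Let $L\ge1$. A function $v:\F^n\to[0,1]$ is \emph{$L$-smooth} if $\|v\|_2^2\le Lq^{n/2}$ and there is a function $w$ with
$$\|w\|_\A\le L\qquad\text{and}\qquad\|v-w\|_2^2\le L^{-13}q^{n/2}.$$
\end{definition}

A single set with small difference set has a smooth majorant. For a union of many such sets, the sum of the majorants may be very large where they overlap. The next lemma avoids this by keeping only clusters of sets which are far from one another.

\begin{lemma}\label{cluster}
Let $2\le K\le B$ and $N=Kq^{n/2}$. Let $H_1,\dots,H_J\subset\F^n$ be disjoint sets with
$$J\le B,\qquad|H_j|\ge N/B,\qquad|H_j-H_j|\le BN.$$
Let $D>1$, let $k$ be an integer with $D^k\ge2B$, and put $L_l=B^{4\cdot40^l}$. Then for every $\nu:\F^n\to[0,\infty)$ there are an integer $0\le l<k$ and an $L_l$-smooth function $v$ such that
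$$\sum_{x\in H_1\cup\dots\cup H_J}\nu(x)\le2kD\sum_{x\in\F^n}v(x)\nu(x).$$
\end{lemma}

\begin{proof}
Write $\nu(S)=\sum_{x\in S}\nu(x)$ and $\nu_*=\nu(H_1\cup\dots\cup H_J)$. We may assume $\nu_*>0$, since otherwise $v=0$ works.

\smallskip\noindent\textbf{Step 1: choice of clusters.} Put
$$\rho(i,j)=1+\log_B\big(|H_i-H_j|/N\big).$$
This function is symmetric and nonnegative, and $\rho(j,j)\le2$. By Lemma \ref{add}(1) and the bound $|H_j|\ge N/B$, it satisfies the triangle inequality. For $l\ge0$, let
$$R_l=2\cdot40^l,\qquad E_l(j)=\bigcup_{i:\ \rho(i,j)\le R_l}H_i\ \supset\ H_j .$$

Call $j$ heavy if $\nu(H_j)\ge\nu_*/(2B)$. The sets $H_j$ with $j$ heavy have total mass at least $\nu_*/2$. For each heavy $j$ there is $0\le l<k$ with
\begin{equation}\label{slow}
\nu(E_{l+1}(j))\le D\,\nu(E_l(j)),
\end{equation}
since otherwise $\nu(E_k(j))>D^k\nu_*/(2B)\ge\nu_*$. Hence we can fix $l<k$ so that the set $\mathcal J$ of heavy indices satisfying \eqref{slow} has $\sum_{j\in\mathcal J}\nu(H_j)\ge\nu_*/(2k)$. Put $R=R_l\ge2$ and $E_j=E_l(j)$. Note that $L_l=B^{2R}$.

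Let $\mathcal C$ be a maximal subset of $\mathcal J$ in which distinct indices satisfy $\rho(i,j)>40R$. By maximality, the sets $E_{l+1}(j)$, $j\in\mathcal C$, cover every $H_i$ with $i\in\mathcal J$. By the triangle inequality, the sets $E_j$, $j\in\mathcal C$, are disjoint. So \eqref{slow} gives
\begin{equation}\label{mass}
\nu\Big(\bigcup_{j\in\mathcal C}E_j\Big)\ge\frac1D\sum_{j\in\mathcal C}\nu(E_{l+1}(j))\ge\frac{\nu_*}{2kD}.
\end{equation}

\smallskip\noindent\textbf{Step 2: a cutoff for each cluster.} Let $j\in\mathcal C$. The set $E_j$ is a union of at most $B$ sets $H_i$, each with $|H_i-H_j|\le B^{R-1}N$. Thus $|E_j-H_j|\le B^RN$. Define
$$\phi_j(x)=\frac1{|H_j|}\sum_{h\in H_j}1_{E_j-H_j}(x-h).$$
Then $0\le\phi_j\le1$, $\phi_j=1$ on $E_j$, and $\phi_j$ is supported on $S_j=E_j-H_j+H_j$. Moreover $\|\phi_j\|_1\le B^RN$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
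$$\|\phi_j\|_\A\le\big(|E_j-H_j|/|H_j|\big)^{1/2}\le B^R.$$
Since $|H_j-H_j|\le B^2|H_j|$, parts (1) and (2) of Lemma \ref{add} give
$$|S_j-H_j|\le\frac{|E_j-H_j|\,|H_j+H_j-H_j-H_j|}{|H_j|}\le B^{R+8}N\le B^{5R}N.$$

\smallskip\noindent\textbf{Step 3: the overlaps are negligible.} Let $i\ne j$ belong to $\mathcal C$, and let $Y=S_i\cap S_j$. We have $|H_i-H_j|>B^{40R-1}N$. By Lemma \ref{add}(1),
$$|Y|\le\frac{|H_i-Y|\,|Y-H_j|}{|H_i-H_j|}\le B^{1-30R}N .$$
Now put $w=\sum_{j\in\mathcal C}\phi_j$ and $v=\min\{w,1\}$. Since $N\le Bq^{n/2}$ and $R\ge2$,
$$\|w\|_\A\le B^{R+1}\le L_l,\qquad\|v\|_2^2\le\|w\|_1\le B^{R+2}q^{n/2}\le L_l\,q^{n/2}.$$
The function $w-v$ is bounded by $B$ and is supported on the union of at most $B^2$ sets $Y$ as above. Hence
$$\|w-v\|_2^2\le B^{5-30R}N\le B^{-26R}q^{n/2}=L_l^{-13}q^{n/2}.$$
So $v$ is $L_l$-smooth. As $v=1$ on each $E_j$ with $j\in\mathcal C$, the lemma follows from \eqref{mass}.
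\end{proof}

\section{Proof of main theorems}

We first prove a version of Proposition \ref{key} for smooth cutoffs, in which all losses are polynomial.

\begin{lemma}\label{four}
Let $L\ge1$, and let $v_t$ be $L$-smooth for each $t\in\F$. If $\|f\|_2\le1$ and $\|f\|_\infty^2\le L^{-13}q^{-n/2}$, then
$$\frac1q\sum_{t\in\F}\sum_{x\in\F^n}v_t(x)|U_tf(x)|^2\le2\big(q^{-1/8}+L^{-1/4}\big).$$
\end{lemma}

\begin{proof}
Let $w_t$ be the approximation to $v_t$ given by the definition, and put
$$V_t=M_t(v_t),\qquad W_t=M_t(w_t),\qquad N=Lq^{n/2}.$$
Each $V_t$ is a positive semidefinite contraction. By \eqref{k4} and \eqref{k3}, for $t\in\F$ and $u\ne t$,
\begin{equation}\label{basic}
\|V_th\|_{[t]}\le N^{1/2}\|h\|_2,\qquad\|(V_t-W_t)h\|_2\le L^{-6}N^{-1/2}\|h\|_{[u]} .
\end{equation}
We claim that if $(t_1,s,t_2,t_3)\in I$ and $s\notin\{t_1,t_2,t_3\}$, then
\begin{equation}\label{claim}
|\langle V_{t_1}V_sV_{t_2}V_{t_3}f,f\rangle|\le5/L .
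\end{equation}
Put $g=V_{t_3}f$. By \eqref{basic}, each of $\|g\|_{[t_3]}$, $\|V_{t_2}g\|_{[t_2]}$ and $\|V_{t_1}f\|_{[t_1]}$ is at most $N^{1/2}$. We prove the claim in three steps.

\smallskip\noindent\textbf{Step 1: replacing $V_s$.} Let $\gamma=\tau_s(t_2)-\tau_s(t_1)$. Write $v_s\chi(\gamma Q)=F_1+F_2$, where $F_1$ keeps the Fourier coefficients of absolute value at least $q^n/(LN)$ and $F_2$ keeps the others. By Plancherel's theorem,
$$\|F_1\|_2\le\|v_s\|_2\le N^{1/2},\qquad\|F_1\|_\A\le q^{-n}\cdot\frac{LN}{q^n}\cdot q^n\|v_s\|_2^2\le L^3.$$
Let $V'=M_s(F_1\chi(-\gamma Q))$, so that $\|V'\|\le L^3$. We apply \eqref{k2} to $V_s-V'=M_s(F_2\chi(-\gamma Q))$ with $u=t_2$ and $t=t_1$. This gives
$$\big|\langle(V_s-V')V_{t_2}g,\,V_{t_1}f\rangle\big|\le q^{-n}\cdot\frac{q^n}{LN}\cdot N=L^{-1}.$$

\smallskip\noindent\textbf{Step 2: replacing $V_{t_2}$ and $V_{t_1}$.} Since $t_2\ne t_3$, \eqref{basic} gives $\|(V_{t_2}-W_{t_2})g\|_2\le L^{-6}$. Hence
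$$\big|\langle V_{t_1}V'(V_{t_2}-W_{t_2})g,f\rangle\big|\le L^{-3}\qquad\text{and}\qquad\|W_{t_2}g\|_2\le2 .$$
By \eqref{k4}, $\|V'W_{t_2}g\|_{[s]}\le2N^{1/2}$. Since $t_1\ne s$, \eqref{basic} gives
$$\big|\langle(V_{t_1}-W_{t_1})V'W_{t_2}g,f\rangle\big|\le2L^{-6}.$$

\smallskip\noindent\textbf{Step 3: passing from height $t_3$ to the paraboloid.} It remains to estimate $\langle W_{t_1}V'W_{t_2}g,f\rangle$. We use \eqref{k1} three times. Taking $t=u=t_3$, we get
$$\|W_{t_2}g\|_{[t_3]}\le LN^{1/2}.$$
By \eqref{schur}, we also have $\gamma=\tau_s(t_3)-\tau_s(\infty)$. So taking $u=t_3$ and $t=\infty$, we get
$$\|V'W_{t_2}g\|_{[\infty]}\le\|F_1\|_\A\,\|W_{t_2}g\|_{[t_3]}\le L^4N^{1/2}.$$
Taking $t=u=\infty$, we get $\|W_{t_1}V'W_{t_2}g\|_1\le L^5N^{1/2}$. The hypothesis on $f$ says that $\|f\|_\infty\le L^{-6}N^{-1/2}$. Therefore
$$\big|\langle W_{t_1}V'W_{t_2}g,f\rangle\big|\le L^{-1}.$$
Adding the four estimates proves \eqref{claim}.

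\smallskip
Now put $\overline V=q^{-1}\sum_tV_t$, and apply Lemma \ref{mix} with $\Phi(t_2,t_3)=V_{t_2}V_{t_3}f$ and $\Psi(t_1,s)=V_sV_{t_1}f$. At most $2q^2$ quadruples of $I$ are not covered by \eqref{claim}, and each contributes at most $1$. Thus
$$q^3\langle\overline V^{\,4}f,f\rangle\le5q^3L^{-1}+2q^2+3q^{5/2}\le5q^3\big(L^{-1}+q^{-1/2}\big).$$
Since $\overline V$ is positive semidefinite and $\|f\|_2\le1$, the spectral theorem and H\"older's inequality give $\langle\overline Vf,f\rangle^4\le\langle\overline V^{\,4}f,f\rangle$. The quantity to be estimated is $\langle\overline Vf,f\rangle$, so the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Put $N=Kq^{n/2}$. Let $C_1=7C+3$, where $C$ is the constant of Lemma \ref{add}(3), and let $B=K^{C_1}$.

Suppose that $E\subset G_t$ has $\Lambda(E)>K^{-7}N^3$. Then $|E|\ge K^{-3}N$ and $\Lambda(E)\ge K^{-7}|E|^3$. By Lemma \ref{add}(3), $E$ has a subset $H$ with $|H|\ge N/B$ and $|H-H|\le BN$. Removing such subsets one at a time, we obtain a partition
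$$G_t=G_t'\cup G_t'',\qquad\Lambda(G_t')\le K^{-7}N^3,$$
where $G_t''$ is a union of at most $B$ disjoint sets satisfying the hypotheses of Lemma \ref{cluster}. By Lemma \ref{two},
\begin{equation}\label{part1}
\frac1q\sum_t\sum_{x\in G'_t}|U_tf(x)|^2\le q^{-1}+K^{-1}.
\end{equation}

Let $D=\min\{K,q^{1/16}\}$, and let $k$ be the least integer with $D^k\ge2B$. Since $2B\le K^{C_1+1}$ and $\log K/\log D\le1+16\kappa$, we have $k\le C_2(1+\kappa)$ for an absolute constant $C_2$. Choose the absolute constant $C_0$ larger than both $52C_140^{C_2}$ and $4C_2^2+1$. Then for every $l<k$,
$$L_l^{13}\le K^{52C_140^k}\le K^{C_0^{1+\kappa}}.$$
By \eqref{flat}, $f$ satisfies the hypotheses of Lemma \ref{four} with $L=L_l$.

For each $t$, we apply Lemma \ref{cluster} to $G_t''$ with $\nu=|U_tf|^2$. It gives an integer $l(t)<k$ and an $L_{l(t)}$-smooth function $v_t$. For each $l<k$, we apply Lemma \ref{four} to the functions $v_t$ with $l(t)=l$, using the zero function at the other heights. As $L_l^{1/4}\ge B\ge K^2$, we obtain
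$$\frac1q\sum_t\sum_{x\in G_t''}|U_tf(x)|^2\le2kD\sum_{l<k}2\big(q^{-1/8}+K^{-2}\big)\le4k^2\big(q^{-1/16}+K^{-1}\big).$$
Together with \eqref{part1}, this proves the proposition. \qed

\subsection{Proof of Theorem \ref{main1}}
Choose $c_0>0$ so small that $a=c_0\log d$ satisfies
\begin{equation}\label{choice}
2aC_0^{1+a}\le n\qquad\text{for every }d\ge5.
\end{equation}
This is possible because $C_0^a=d^{\,c_0\log C_0}$. In particular $a\le n/64$. Define
$$\omega=\frac n2+a,\qquad r_*=2+\frac2\omega,\qquad p_*'=\frac{n}{n+2}\,r_* .$$
Then $2\le\omega\le n$ and $r_*<r_d$. We also have
$$\theta:=r_*\Big(\frac12-\frac1{p_*}\Big)=\frac2n-\frac1\omega=\frac{2a}{n\omega}>0.$$

We first prove a restricted weak type estimate at $(p_*,r_*)$. Let $E\subset P$ and $\mu>0$, and let $G=\{m\in\F^d:|(Ed\sigma)^\vee(m)|\ge\mu\}$. We shall show that
\begin{equation}\label{weak}
\mu^{r_*}|G|\lesssim\big(|E|/q^n\big)^{r_*/p_*}.
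\end{equation}
We may assume that $G$ is nonempty. Put $f=|E|^{-1/2}1_E$ and $N=|E|/(q^n\mu^2)$. By \eqref{slice}, the slices of $G$ are
$$G_t=\{x\in\F^n:|U_tf(x)|^2\ge1/N\}.$$
Since $\|U_tf\|_2=1$, we have $N\ge1$ and $|G_t|\le N$. Let
$$\lambda=\frac1q\sum_t\sum_{x\in G_t}|U_tf(x)|^2\le1 .$$
Then $|G|\le qN\lambda$, so $\mu^{r_*}|G|\le(|E|/q^n)^{r_*/2}\,qN^{-1/\omega}\lambda$. It therefore suffices to prove that
$$\lambda\lesssim\delta:=q^{-1}N^{1/\omega}\big(q^n/|E|\big)^{\theta}.$$
Clearly $\delta\ge q^{-1}$. Introduce the parameters
$$y=Nq^{-n/2},\qquad z=\big(|E|q^{-n/2}\big)^{2a/n}\le q^a .$$
A direct computation gives $\delta=(y/z)^{1/\omega}$. By Lemma \ref{two},
\begin{equation}\label{easy}
\lambda\le q^{-1}+\min\{1,y\}\le\delta+\min\{1,y\}.
\end{equation}

\smallskip\noindent\textbf{(Case 1)} Suppose that $z\le2$. Then $\min\{1,y\}\le y^{1/\omega}\le2\delta$, and \eqref{easy} suffices.

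\smallskip\noindent\textbf{(Case 2)} Suppose that $z>2$, and that $y\ge z$ or $y\le1/z$. If $y\ge z$, then $\delta\ge1$. If $y\le1/z$, then $\delta\ge y^{2/\omega}\ge y$, because $\omega\ge2$ and $y<1$. Again \eqref{easy} suffices.

\smallskip\noindent\textbf{(Case 3)} Suppose that $z>2$ and $1/z<y<z$. We apply Proposition \ref{key} with $K=z$. We have $|G_t|\le Kq^{n/2}$ and $\kappa\le a$. By \eqref{choice},
$$\|f\|_\infty^2=|E|^{-1}=K^{-n/(2a)}q^{-n/2}\le K^{-C_0^{1+\kappa}}q^{-n/2}.$$
Hence $\lambda\lesssim z^{-1}+q^{-1/16}$. On the other hand, $\delta\ge z^{-2/\omega}$. This is at least $z^{-1}$, since $\omega\ge2$. It is also at least $q^{-2a/\omega}\ge q^{-1/16}$, since $a\le n/64$. So $\lambda\lesssim\delta$, and \eqref{weak} is proved.

\smallskip
Finally we interpolate. The pairs $(p_*,r_*)$, $(2,\frac{2d+2}{d-1})$ and $(1,\infty)$ all satisfy
\begin{equation}\label{line}
\frac1p+\frac{d+1}{d-1}\cdot\frac1r=1 .
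\end{equation}
A solution of \eqref{line} has $p\le r$ exactly when $r\ge2+2/n$, and we have $r_*\ge2+2/n$. We apply the off-diagonal Marcinkiewicz theorem \cite[Theorem 1.4.19]{Gr14} to \eqref{weak} and \eqref{ST}. For a linear operator, it turns two restricted weak type estimates with distinct $p$ and distinct $r$ into strong estimates at all intermediate points with $p\le r$. The constants do not depend on the underlying measure spaces. Thus $R_P^*(p\to r)\lesssim1$ for all solutions of \eqref{line} with $r_*<r<\frac{2d+2}{d-1}$.

For the solutions with $r\ge\frac{2d+2}{d-1}$, we interpolate \eqref{ST} with the trivial bound $R_P^*(1\to\infty)\le1$. Since $d\sigma$ is a probability measure, each estimate remains true when $p$ is increased. As $r_*<r_d$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{main2} and Corollary \ref{cor}}
In Theorem \ref{main2}, sufficiency is Theorem \ref{main1}, and necessity is \eqref{nec} with $k=(d-1)/2$.

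For the corollary, choose $d(M)\ge5$ with $c_0\log d(M)\ge M+1$. If $d\ge d(M)$ and $r\ge2+4/(d+M)$, then $r\ge r_d>r_*\ge2d/(d-1)$. Hence $r\ge\frac{d+1}{d-1}r'$, and Theorem \ref{main1} applies with $p=r$. \qed

\begin{table}[ht]
\caption{Extension estimates for paraboloids in higher dimensions}
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|l|l|}
\hline
Case & $R_P^*(p\to r)\lesssim1$ & Source\\
\hline
(A), $d\ge6$ & $p=2,\ r>\frac{6d+8}{3d-2}$ & \cite{Ko20}\\
 & $p=2,\ r=2+\frac4d$ & \cite{IKL20,Le26a} (best $r$ for $p=2$)\\
 & $p=p_d,\ r=2+\frac4{d-1+c_0\log d}$ & Theorem \ref{main1}\\
\hline
(B), $d\ge7$ & $p=2,\ r>\frac{6d+10}{3d-1}$ & \cite{Ko20}\\
 & $p=2,\ r=2+\frac4d$ & \cite{KPV21}\\
 & $p=2,\ r=2+\frac4{d+1}$ & (conjectured best $r$ for $p=2$)\\
 & $p=p_d,\ r=2+\frac4{d-1+c_0\log d}$ & Theorem \ref{main1}\\
\hline
(C), $d\ge5$ & $p=2,\ r=2+\frac4{d-1}$ & \cite{MT04} (best $r$ for $p=2$)\\
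 & the estimate \eqref{Lewko} & \cite{Le19} ($-1$ a square)\\
 & $p=p_d,\ r=2+\frac4{d-1+c_0\log d}$ & Theorem \ref{main2} (sharp $p$)\\
 & $p=r=2+\frac2{d-1}$ & (conjectured)\\
\hline
\end{tabular}
\end{center}
\end{table}

\end{document}
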